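# Optimal stopping of the maximum process and the best constant in the lower Burkholder–Davis–Gundy inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve explicitly an optimal stopping problem for the running maximum of a self-similar process without positive jumps, in which the reward is a concave power of time. This yields a formula for the best constant in the Burkholder–Davis–Gundy inequality $\mathbb E\langle M\rangle_\infty^{p/2}\le C\,\mathbb E\sup_t|M_t|^p$ for continuous local martingales, for every $0<p<2$. Previously this constant was characterised through an integro-differential equation and computed numerically [Schachermayer and Stebegg, *Bernoulli* **24** (2018)]. We show that it is an explicit average over $(0,r_p)$, where $r_p$ is the first zero of the derivative of order $p/2$ of the density of the Brownian exit time from $[-1,1]$. The same formula gives the best constants for Bessel processes, for the one-sided maximum and the range of Brownian motion, and for spectrally negative stable processes.

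*Keywords:* optimal stopping, maximum process, Burkholder–Davis–Gundy inequality, scale functions, continuous fit, self-decomposable laws.

## 1. Introduction

Let $X=\{X_t:t\ge0\}$ be an adapted process on a filtered probability space $(\Omega,\mathcal F,\mathbb F,\mathbb P)$ satisfying the usual conditions. Suppose that $X_0=0$ and that the paths of $X$ are càdlàg, unbounded above and free of positive jumps. Put
$$\overline X_t:=\sup_{u\le t}X_u,\qquad T_s:=\inf\{t\ge0:X_t>s\},\qquad T:=T_1 .$$
We have in mind strong Markov processes that are self-similar with index $\alpha>0$. Two examples are the modulus $|B|$ of a Brownian motion and a spectrally negative stable process reflected at its infimum. The precise hypotheses are in Section 3.

Fix $0<p<\alpha$ and write $\beta:=p/\alpha$. We study the optimal stopping problem
$$V_C^*(t,s)=\sup_{\tau\in\mathcal M_s}\mathbb E\big[(t+\tau-T_s)^\beta-C\,\overline X_\tau^{\,p}\big],\qquad t,s,C>0, \tag{1}$$
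where $\mathcal M_s$ is the set of stopping times $\tau\ge T_s$ with $\mathbb E\overline X_\tau^{\,p}<\infty$. In Markovian terms, $X$ starts from its maximum $s$ when the clock shows $t$. Our main aim is to find the smallest $C$ such that
$$\mathbb E\,\tau^{\beta}\le C\,\mathbb E\,\overline X_\tau^{\,p}\qquad\text{for all stopping times }\tau. \tag{2}$$
We shall see that this is also the smallest $C$ for which (1) is finite. Both problems are solved in terms of the function
$$G(y)=\mathbb E\big[(y-T)^{-\beta};\,T<y\big].$$
The best constant is an average of an explicit function with respect to $dG$, taken up to the point where $G$ reaches its maximum.

In the classical stopping problems for the maximum process, time enters through a discount factor or an additive cost [5, 14, 20]. The optimal boundary then solves an ordinary differential equation. For spectrally negative Lévy processes, Ott [13] and Kyprianou and Ott [10] expressed this equation through scale functions and showed how smooth and continuous fit depend on the paths. A principal use of the theory has been to prove sharp maximal inequalities. A power of $\tau$ adds the clock to the state space, however, and Obłój [12, Section 6] remarks that the method does not seem to reach such inequalities.

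The most prominent of them is the Burkholder–Davis–Gundy (BDG) inequality, whose lower half is (2) with $X=|B|$. For $p\ge2$ the best constant follows from the work of Davis [4]. For $0<p<2$ the closest earlier result is due to Schachermayer and Stebegg [19]. They characterised the constant by the solvability of an integro-differential equation and obtained the value $1.27267$ for $p=1$ numerically. For Brownian motion they also found that one stops only at the maximum, that the rule is of threshold type, and that smooth fit fails. To our knowledge, no formula for the constant was known for any $p<2$. For martingales with jumps and $p=1$ the best constant is $\sqrt3$, by Burkholder [2].

Our method is to study the occupation measure of a stopping time instead of the value function, as in the linear programming approach to optimal stopping [3]. The ratio $T_s/s^\alpha$ is a process of Ornstein–Uhlenbeck type in logarithmic time [8]. Its occupation measures satisfy a Volterra equation related to the one that Sato and Yamazato [18] used for self-decomposable laws. The new step is a comparison principle: the distribution function of every such measure, divided by $G$, is nondecreasing. We do not treat the reverse BDG inequality, where one may also wish to stop away from the maximum.

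Section 2 explains the application to martingales, and Section 3 fixes notation. The results are stated in Section 4, motivated in Section 5 and proved in Section 6. Section 7 contains examples.

## 2. Application to continuous martingales

Let $M$ be a continuous local martingale with $M_0=0$. The lower BDG inequality states that for each $p>0$ there is a constant $C_p$, independent of $M$, such that
$$\mathbb E\,\langle M\rangle_\infty^{p/2}\le C_p\,\mathbb E\sup_{t\ge0}|M_t|^p. \tag{3}$$
From now on $C_p$ denotes the smallest such constant.

By the Dambis–Dubins–Schwarz theorem [16, Chapter V], on an enlarged space we have $M=B_{\langle M\rangle}$. Here $B$ is a Brownian motion in a filtration for which $\langle M\rangle_\infty$ is a stopping time. Conversely, every stopped Brownian motion is a continuous local martingale. Since $\mathbb F$ is arbitrary, $C_p$ is the best constant in (2) for $X=|B|$.

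The same time change applies when $\sup|M|$ is replaced by $\sup M$ or by $\sup M-\inf M$. For conformal martingales it leads to the two-dimensional Bessel process.

## 3. Notation and auxiliary results

We write $*$ for convolution on $[0,\infty)$ and $\widehat{\ }$ for the Laplace transform.

### 3.1. Passage times

Put $Z(\lambda):=1/\mathbb E[e^{-\lambda T}]$. We assume the following throughout.

- **(H1)** For $0\le s<s'$, the increment $T_{s'}-T_s$ is independent of $\mathcal F_{T_s}$.
- **(H2)** For $s>0$, $T_s$ has the law of $s^\alpha T$.
- **(H3)** As $\lambda\to\infty$, $Z(\lambda)$ grows faster than every power of $\lambda$, and $\log Z(\lambda)=o(\lambda)$.

As $X_{T_s}=s$, the first two hypotheses hold for self-similar strong Markov processes. We also assume $\mathbb ET^\beta<\infty$, since otherwise $\tau=T$ violates (2) for every $C$.

By (H1) and (H2), $T$ is self-decomposable, and by (H3) its law has no drift. Hence [17, Corollary 15.11] there is a nonincreasing, right-continuous function $k$, with $k(\infty)=0$, such that
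$$\log Z(\lambda)=\int_0^\infty(1-e^{-\lambda y})\frac{k(y)}y\,dy,\qquad\text{so that}\qquad \widehat k=Z'/Z. \tag{4}$$
We have $k(0+)=\infty$, because a bounded $k$ would give $Z$ polynomial growth. The moment assumption is equivalent to $\int_1^\infty y^{\beta-1}k(y)\,dy<\infty$ [17, Theorem 25.3]. Define $\nu$ by $\nu(y,\infty)=k(y)$, and put
$$\Xi(\lambda):=\lambda\widehat k(\lambda)=\int(1-e^{-\lambda z})\,\nu(dz).$$

Since $k(0+)=\infty$, the characteristic function of $T$ decays faster than every power. So $T$ has a density $f\in C^\infty(\mathbb R)$ that vanishes on $(-\infty,0]$ and at infinity. By (4), $yf(y)=k*f(y)$. If $f(y)=0$ for some $y>0$, repeated use of this equation gives $f=0$ on $(0,y]$, which contradicts $\log Z(\lambda)=o(\lambda)$. Thus $f>0$ on $(0,\infty)$.

Set $S_u:=T_{u^{1/\alpha}}$ and $\mathcal G_u:=\mathcal F_{S_u}$. The process $S$ is nondecreasing and right-continuous, with $S_0=0$ and independent increments relative to $(\mathcal G_u)$. Moreover,
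$$\mathbb E\,e^{-\lambda(S_v-S_u)}=\frac{Z(\lambda u)}{Z(\lambda v)}=\exp\Big(-\int_u^v\Xi(\lambda w)\frac{dw}w\Big).$$
By the Lévy–Itô decomposition, $S$ is the sum of its jumps, and the points $(u,\Delta S_u/u)$ form a $(\mathcal G_u)$-Poisson random measure with intensity $u^{-1}du\,\nu(dz)$.

### 3.2. Scale functions

Define
$$G(y):=\int_0^yz^{-\beta}f(y-z)\,dz,\qquad g:=G',\qquad\text{so that}\qquad \widehat G(\lambda)=\frac{\Gamma(1-\beta)\lambda^{\beta-1}}{Z(\lambda)}. \tag{5}$$
Up to the factor $\Gamma(1-\beta)$, $g$ is the Riemann–Liouville derivative of $f$ of order $\beta$. The function $G$ is smooth and strictly positive on $(0,\infty)$. It vanishes to infinite order at $0$ and tends to $0$ at infinity. Define also
$$h(y):=\int_0^\infty(y+z)^{\beta-1}k(z)\,dz=\frac1{\Gamma(1-\beta)}\int_0^\infty e^{-\lambda y}\lambda^{-\beta}\frac{Z'(\lambda)}{Z(\lambda)}\,d\lambda. \tag{6}$$
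This function is smooth, positive and strictly decreasing, and $h(y)=O(y^{\beta-1})$ as $y\downarrow0$.

Let $\kappa:=k+1-\beta$, which is strictly positive and nonincreasing. Introduce the operator
$$\mathcal AN(y):=yN(y)-\kappa*N(y).$$
By (4) and (5), $-\widehat G'=\widehat\kappa\,\widehat G$. Therefore
$$\mathcal AG=0\qquad\text{and, on differentiating,}\qquad yg(y)+\beta G(y)=k*g(y). \tag{7}$$

For $x>0$, let $W(x,\cdot)$ be the continuous solution of
$$yW(x,y)=1+\int_x^y\big(k(y-z)-\beta\big)W(x,z)\,dz,\qquad y\ge x. \tag{8}$$
Choose $\lambda_0$ with $\widehat k(\lambda_0)+\beta/\lambda_0\le x/2$. The contraction principle gives existence, uniqueness and the bound $|W(x,y)|\le2x^{-1}e^{\lambda_0(y-x)}$. Transforming (8) gives a linear differential equation, whose solution is, by (H3),
$$\int_x^\infty e^{-\lambda y}W(x,y)\,dy=\frac{\lambda^\beta}{Z(\lambda)}\int_\lambda^\infty \frac{Z(z)e^{-xz}}{z^{1+\beta}}\,dz,\qquad\lambda>\lambda_0 .$$
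The function $W$ plays the role of the scale function $W^{(q)}$ in [13], with the negative discount rate $q=-\beta$. For related functions see Loeffen and Patie [11].

### 3.3. The known case $p\ge2$

Let $a_p$ be the smallest positive zero of $z\mapsto{}_1F_1(-p/2;1/2;z^2/2)$. Davis [4] proved that, for $p\ge2$, the best constant in $\mathbb E\tau^{p/2}\le C\,\mathbb E|B_\tau|^p$, over bounded $\tau$, is $a_p^{-p}$. The constant is approached by passage times of $|B|$ over square-root boundaries, and at these times $|B|$ is at its maximum. Hence $C_p=a_p^{-p}$ for $p\ge2$. This fact is not used below.

## 4. Main results

### 4.1. The best constant

We begin with the shape of $G$.

**Lemma 4.1.**

(a) *There is $r^*\in(0,\infty)$ such that $g>0$ on $(0,r^*)$, $g(r^*)=0$ and $g\le0$ on $(r^*,\infty)$.*

(b) *The function*
$$H(r):=\frac1{G(r)}\int_0^rh(y)g(y)\,dy,\qquad 0<r\le r^*,$$
*is continuous and strictly decreasing. It satisfies $H>h$ and $H(0+)=h(0+)\in(0,\infty]$.*

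**Theorem 4.2.** *The smallest constant in (2) is*
$$C^*:=H(r^*)=\frac1{G(r^*)}\int_0^{r^*}h(y)g(y)\,dy .$$
*With this constant, (2) is strict whenever $0<\mathbb E\overline X_\tau^{\,p}<\infty$. The constant is approached as $r\uparrow r^*$ by the stopping times*
$$\tau_r:=T_{\varsigma_r},\qquad \varsigma_r:=\inf\{a\ge1:T_a>ra^\alpha\}.$$

Let $D_\gamma$ denote the parabolic cylinder function. For Brownian motion the theorem takes the following form.

**Corollary 4.3.** *For $0<p<2$ put*
$$\Theta_p(y):=y^{-1-p/2}\sum_{n=0}^\infty(-1)^ne^{-(2n+1)^2/(4y)}D_{p+1}\Big(\frac{2n+1}{\sqrt y}\Big),$$
$$h_p(y):=\frac{2^{p/2}}{\Gamma(1-p/2)}\int_0^\infty w^{-p}e^{-yw^2/2}\tanh w\,dw,$$
*and let $r_p$ be the smallest positive zero of $\Theta_p$. The best constant in the BDG inequality (3) is*
$$C_p=\frac{\int_0^{r_p}h_p(y)\Theta_p(y)\,dy}{\int_0^{r_p}\Theta_p(y)\,dy}.$$
*Moreover, $C_p^{1/p}\sim\frac2\pi\sqrt{2\log(1/p)}$ as $p\downarrow0$.*

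Together with Section 3.3, this gives $C_p$ explicitly for all $p>0$.

### 4.2. The optimal stopping problem

**Theorem 4.4.** *Let $t,s>0$ and $x:=t/s^\alpha$.*

(a) *If $C<C^*$, then $V_C^*(t,s)=\infty$.*

(b) *If $C^*\le C<h(0+)$, let $b\in(0,r^*]$ be the unique solution of $H(b)=C$. Then*
$$V_C^*(t,s)=t^\beta-Cs^p+\beta s^p\int_x^{b\vee x}\big(C-h(y)\big)W(x,y)\,dy .$$
*If $C>C^*$, an optimal stopping time is*
$$\tau^*=T_\varsigma,\qquad \varsigma:=\inf\{a\ge s:t+T_a-T_s>ba^\alpha\}.$$

(c) *If $C\ge h(0+)$, then $V_C^*(t,s)=t^\beta-Cs^p$ and $\tau^*=T_s$ is optimal.*

**Remark 4.5.** By (8), $W(x,y)\to1/b$ as $x\uparrow b$, uniformly in $y\in[x,b]$. Hence in case (b) the function $t\mapsto V^*_C(t,1)$ is continuous at $b$, while its derivative jumps there by $\beta(C-h(b))/b>0$. This identifies the size of the non-smooth pasting found in [19].

## 5. A guess via the principle of continuous fit

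This section is heuristic and is not used in the proofs.

While $\overline X$ is constant, waiting costs nothing. It is therefore enough to choose a level $s$ and stop at $T_s$. By scaling, only the ratio $R$ of the clock to $s^\alpha$ should matter. As $s$ grows, $R$ drifts downwards, and each excursion of $X$ from its maximum makes $R$ jump upwards.

The expected net gain per unit increase of $s^p$ is $h(R)-C$. Since $h$ decreases, we expect to stop once $R$ exceeds some level $b$. This level can only be crossed by a jump, so the situation resembles the bounded variation case of [13], and we expect continuous fit.

Consider the occupation density of $R$ before stopping, weighted by $d(s^p)$. Below $b$ it should solve the second equation in (7), apart from a source term at the starting point. If the starting point is $b$ itself, the density is thus a multiple of $g$. Continuous fit says that the net gain from this starting point is zero, that is,
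$$\int_0^b\big(h(y)-C\big)g(y)\,dy=0 .$$
An occupation density cannot be negative, so $b$ cannot exceed the first zero $r^*$ of $g$. The smallest admissible $C$ should therefore be $H(r^*)$.

## 6. Proofs of main results

Replacing $X$ by $s^{-1}X_{s^\alpha\cdot}$ preserves (H1)–(H3) and the law of $T$. We may therefore take $s=1$ and $t=x$ in (1). We treat two cases together, the first for Theorem 4.2 and the second for Theorem 4.4:

- **(I)** $u_0=0$, $Y_u=S_u$ and $N_0=0$.
- **(II)** $u_0=1$, $Y_u=x+S_u-S_1$ and $N_0(y)=\beta\int_x^{y\vee x}W(x,z)\,dz$.

Put $R_u:=Y_u/u$. In case (I), each $R_u$ has the law of $T$. In case (II), integrating (8) gives
$$\mathcal AN_0(y)=\beta(y-x)^+. \tag{9}$$

Let $\mathcal S$ be the set of $(\mathcal G_u)$-stopping times $\sigma\ge u_0$ with $\mathbb E\sigma^\beta<\infty$. Suppose that $\tau\ge S_{u_0}$ is an $\mathbb F$-stopping time with $\mathbb E\overline X_\tau^{\,p}<\infty$, and put $\sigma:=\overline X_\tau^{\,\alpha}$. Since $\overline X$ is continuous, $\{\sigma\le u\}=\{\tau\le S_u\}\in\mathcal G_u$. Hence $\sigma\in\mathcal S$ and $\tau\le S_\sigma$.

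Conversely, let $\sigma\in\mathcal S$. Then $\overline X_{S_\sigma}^{\,\alpha}=\sigma$, and $S_\sigma$ is an $\mathbb F$-stopping time because
$$\{S_\sigma<t\}=\bigcup_{u\in\mathbb Q_+}\{\sigma<u,\ S_u<t\}\in\mathcal F_t .$$
Both problems thus reduce to maximising $\mathbb E[Y_\sigma^\beta-C\sigma^\beta]$ over $\mathcal S$.

For $\sigma\in\mathcal S$ define the finite measures
$$m_\sigma(dy):=\mathbb E\int_{u_0}^\sigma\beta u^{\beta-1}1_{\{R_u\in dy\}}\,du,\qquad \mu_\sigma(dy):=\mathbb E[\sigma^\beta;R_\sigma\in dy],$$
and the function $N_\sigma(y):=m_\sigma[0,y]+N_0(y)$.

**Lemma 6.1.** *For $\sigma\in\mathcal S$, the function $N_\sigma$ is continuous, and*
$$\mathbb E[Y_\sigma^\beta-C\sigma^\beta]=Y_{u_0}^\beta-Cu_0^\beta+\int(h-C)\,dm_\sigma, \tag{10}$$
$$\mathcal AN_\sigma(y)=\beta\int(y-z)^+\mu_\sigma(dz). \tag{11}$$

*Proof.* The process $Y^\beta$ increases only by jumps. A point $(u,z)$ of the Poisson measure increases it by $u^\beta\big((R_{u-}+z)^\beta-R_{u-}^\beta\big)$, and
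$$\int\big((y+z)^\beta-y^\beta\big)\nu(dz)=\beta h(y).$$
The compensation formula gives $\mathbb EY_\sigma^\beta=Y_{u_0}^\beta+\int h\,dm_\sigma$. The total mass of $m_\sigma$ is $\mathbb E\sigma^\beta-u_0^\beta$, so (10) follows.

Next, $dR_u=-R_u\,du/u+dS_u/u$. Apply the change of variables formula and the compensation formula to $u^\beta e^{-\lambda R_u}$. In case (I) this process tends to $0$ as $u\downarrow0$. All terms are integrable because $\mathbb E\sigma^\beta<\infty$. We obtain
$$\beta\big(\widehat\mu_\sigma(\lambda)-u_0^\beta e^{-\lambda x}\big)=\int\big(\beta+\lambda y-\Xi(\lambda)\big)e^{-\lambda y}\,m_\sigma(dy),$$
where the term containing $x$ is absent in case (I).

Let $F(y)=m_\sigma[0,y]$. Since $\widehat\kappa(\lambda)=(\Xi(\lambda)+1-\beta)/\lambda$, the right-hand side is $\lambda^2$ times the Laplace transform of $\mathcal AF$. Inverting and using (9) gives (11) almost everywhere. Both sides of (11) are right-continuous, so it holds everywhere. As $\kappa*N_\sigma$ is continuous and $m_\sigma\{0\}=0$, the function $N_\sigma$ is continuous. ∎

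The next lemma is the comparison principle on which the proofs rest.

**Lemma 6.2.** *Let $N$ be continuous on $[0,\infty)$, and put $Q:=\mathcal AN$ and $\rho:=N/G$.*

(a) *Suppose that $Q$ is nondecreasing, that $\rho\ge0$ near $0$ and that $\rho(0+)=0$. Then $\rho$ is nondecreasing on $(0,\infty)$, and*
$$y\big(N(y)-\rho(y_0)G(y)\big)\ge Q(y)-Q(y_0),\qquad 0<y_0<y. \tag{12}$$

(b) *If $\rho$ is nondecreasing and $Q(r)=0$, then $\rho$ is constant on $(0,r]$.*

*Proof.* (a) Suppose that $\rho\le\rho(y_0)$ on $(0,y_0]$, and put $n:=N-\rho(y_0)G$. Then $n\le0$ on $(0,y_0]$, $n(y_0)=0$, and $\mathcal An=Q$ by (7). For $y>y_0$, subtracting the equations at $y$ and $y_0$ gives
$$yn(y)=Q(y)-Q(y_0)+\int_0^{y_0}\big(\kappa(y-z)-\kappa(y_0-z)\big)n(z)\,dz+\int_{y_0}^y\kappa(y-z)n(z)\,dz .$$
The first integral is nonnegative because $\kappa$ is nonincreasing. Hence
$$yn(y)\ge Q(y)-Q(y_0)+\int_{y_0}^y\kappa(y-z)n(z)\,dz. \tag{13}$$

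Now fix $y_1>0$. By the assumptions at $0$, the supremum of $\rho$ over $(0,y_1]$ is attained at some $y_0$. For this $y_0$ we have $n\le0$ on $(0,y_1]$, so (13) gives
$$y_0|n(y)|\le\int_{y_0}^y\kappa(y-z)|n(z)|\,dz,\qquad y_0\le y\le y_1 .$$
Thus $K:=\sup_{[y_0,y_1]}e^{-\lambda y}|n(y)|$ satisfies $y_0K\le\widehat\kappa(\lambda)K$. Taking $\lambda$ large shows that $n=0$ on $[y_0,y_1]$. Hence $\rho(y_1)=\sup_{(0,y_1]}\rho$. As $y_1$ was arbitrary, $\rho$ is nondecreasing.

It follows that (13) holds for every $y_0$, with $n\ge0$ on $[y_0,\infty)$. This proves (12).

(b) The function $n=N-\rho(r)G$ is nonpositive on $(0,r]$ and vanishes at $r$. So $0=Q(r)=-\kappa*n(r)$. Since $\kappa>0$, we get $n=0$ on $(0,r]$. ∎

**Lemma 6.3.** *For every $\sigma\in\mathcal S$, the ratio $N_\sigma/G$ is nondecreasing.*

*Proof.* Suppose first that $\sigma\le j$ for an integer $j$. In case (II), $R_u\ge x/j$ for $u\le\sigma$, so $N_\sigma$ vanishes near $0$. In case (I),
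$$0\le N_\sigma(y)\le j^\beta\,\mathbb P(T\le y)\le j^\beta y^\beta G(y).$$
In both cases Lemma 6.2(a) applies, by (11). For general $\sigma$, use $\sigma\wedge j$ and let $j\to\infty$. ∎

We now compute the occupation measures of the threshold rules $\sigma_r:=\inf\{u\ge1:R_u>r\}$. Put $\ell:=f$ in case (I) and $\ell:=\beta W(x,\cdot)$ in case (II).

**Lemma 6.4.** *Suppose that $g(r)>0$ and, in case (II), that $x\le r$. Then $\sigma_r\in\mathcal S$ and*
$$N_{\sigma_r}(y)=\frac{\ell(r)}{g(r)}\,G(y),\qquad 0<y\le r .$$

*Proof.* We have $R_u\le r$ for $1\le u<\sigma_r$. Hence, for $\sigma=\sigma_r\wedge j$,
$$N_\sigma(y)=N_\sigma(r)+\int_r^y\ell(z)\,dz,\qquad y\ge r. \tag{14}$$
By Lemma 6.3, the right derivative of $N_\sigma/G$ at $r$ is nonnegative. This gives $N_\sigma(r)\le\ell(r)G(r)/g(r)$. As $m_\sigma(r,\infty)\le1$, the mass of $m_\sigma$ is bounded uniformly in $j$. Thus $\sigma_r\in\mathcal S$, and (14) also holds for $\sigma=\sigma_r$, which we take from now on.

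We claim that $R_\sigma>r$ almost surely. Right-continuity gives $R_\sigma\ge r$. For $\theta>0$,
$$R_{\sigma e^\theta}\le e^{-\theta}R_\sigma+\sum_{\sigma<u\le\sigma e^\theta}\frac{\Delta S_u}u .$$
As a process in $\theta$, the sum is a driftless subordinator with Lévy measure $\nu$. It is therefore $o(\theta)$ almost surely as $\theta\downarrow0$ [1, Proposition III.8]. On $\{R_\sigma=r\}$ we would have $R<r$ immediately after $\sigma$, contrary to the definition of $\sigma$. This proves the claim.

Consequently $\mu_\sigma[0,r]=0$. By (11), $\mathcal AN_\sigma$ vanishes at $r$ and is differentiable there. Lemmas 6.2(b) and 6.3 give $N_\sigma=cG$ on $(0,r]$ for some $c$.

Together with (14), this shows that $N_\sigma$ has a locally bounded density. So $\kappa*N_\sigma$ is continuously differentiable. It follows that $yN_\sigma(y)=\mathcal AN_\sigma(y)+\kappa*N_\sigma(y)$ is differentiable at $r$. Equating the one-sided derivatives of $N_\sigma$ yields $cg(r)=\ell(r)$. ∎

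*Proof of Lemma 4.1.* (a) Suppose that $g(r)>0$, and apply Lemma 6.4 in case (I). The interval $0<u<1$ contributes $f(y)\,dy$ to $m_{\sigma_r}$. Therefore
$$\frac{f(r)}{g(r)}\,g\ge f>0\qquad\text{on }(0,r).$$
So the open set $\{g>0\}$ is of the form $(0,r^*)$. It is nonempty because $G(0)=0<G(1)$. It is bounded because $G(\infty)=0$. Continuity gives $g(r^*)=0$.

(b) By (a), $H(r)$ is an average of the strictly decreasing function $h$ over $(0,r)$. Hence $h(r)<H(r)\le h(0+)$, and $H'=(h-H)g/G<0$ on $(0,r^*)$. ∎

The next lemma gives the upper bound in both theorems.

**Lemma 6.5.** *Let $0<b\le r^*$ and $C=H(b)$. For every $\sigma\in\mathcal S$,*
$$\int(h-C)\,dm_\sigma\le\int_0^b(C-h)\,dN_0-\int_{(b,\infty)}(C-h)\,dm_\sigma ,$$
*and $C-h>0$ on $[b,\infty)$. Equality holds if $N_\sigma/G$ is constant on $(0,b]$.*

*Proof.* Let $c=N_\sigma(b)/G(b)$. By Lemma 6.3, $N_\sigma\le cG$ on $(0,b]$. Write $h(y)-C=h(b)-C+\int_y^b|h'|$ and use Fubini's theorem:
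$$\begin{aligned}\int_0^b(h-C)\,dN_\sigma&=(h(b)-C)N_\sigma(b)+\int_0^bN_\sigma|h'|\,dy\\&\le c\Big[(h(b)-C)G(b)+\int_0^bG|h'|\,dy\Big]\\&=c\int_0^b(h-C)g\,dy=0 .\end{aligned}$$
There is equality if $N_\sigma=cG$ on $(0,b]$. Now substitute $dm_\sigma=dN_\sigma-dN_0$. Finally, $h(b)<H(b)=C$ and $h$ is decreasing. ∎

*Proof of Theorem 4.2.* We work in case (I). Let $\tau$ be a stopping time with $\mathbb E\overline X_\tau^{\,p}<\infty$, and put $\sigma=\overline X_\tau^{\,\alpha}$. By (10) and Lemma 6.5 with $b=r^*$,
$$\mathbb E\tau^\beta-C^*\,\mathbb E\overline X_\tau^{\,p}\le\mathbb E[S_\sigma^\beta-C^*\sigma^\beta]\le-\int_{(r^*,\infty)}(C^*-h)\,dm_\sigma\le0 .$$
This proves (2) with $C=C^*$.

Suppose that $\mathbb P(\sigma>0)>0$. The event $\{\sigma>0\}\in\mathcal G_0$ is independent of $R_u$, so
$$\mathbb P(\sigma>u,\ R_u>r^*)\ge\mathbb P(\sigma>0)\,\mathbb P(T>r^*)-\mathbb P(0<\sigma\le u).$$
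The right-hand side is positive for small $u$. Hence $m_\sigma(r^*,\infty)>0$, and the inequality is strict.

Now let $C<C^*$ and $r<r^*$. We have $\tau_r=S_{\sigma_r}$. By (10), (14) and Lemma 6.4,
$$\mathbb E\tau_r^\beta-C\,\mathbb E\overline X_{\tau_r}^{\,p}=\frac{f(r)G(r)}{g(r)}\big(H(r)-C\big)+\int_r^\infty(h-C)f\,dy .$$
As $r\uparrow r^*$, the last integral stays bounded. The first term tends to $+\infty$, because $g(r)\to0+$, $f(r^*)>0$ and $H(r)\to C^*>C$. So (2) fails for $\tau_r$ when $r$ is close to $r^*$. ∎

*Proof of Theorem 4.4.* We work in case (II). By (10),
$$V^*_C(x,1)=x^\beta-C+\sup_{\sigma\in\mathcal S}\int(h-C)\,dm_\sigma .$$
Part (c) follows at once, since then $h<C$ everywhere.

(b) Lemma 6.5 bounds the supremum by $\int_0^b(C-h)\,dN_0$, which is the value claimed. If $x>b$, this bound is zero and is attained by $\sigma_b=1$.

Let $x\le b$ and $C>C^*$, so that $b<r^*$. The measure $m_{\sigma_b}$ is carried by $[0,b]$, and $N_{\sigma_b}/G$ is constant on $(0,b]$ by Lemma 6.4. So $\sigma_b$ attains the bound, and $S_{\sigma_b}=\tau^*$.

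For $C=C^*$, note that $V^*_{C^*}\ge V^*_C$ for all $C>C^*$. As $C\downarrow C^*$ we have $b\uparrow r^*$, so the value $V_C^*$ converges to the upper bound for $V^*_{C^*}$.

(a) Since $V_C^*$ is nondecreasing in $t$, we may assume $x<r^*$. By (9), we can apply (12) to $N_0$ with $y_0=r^*$. Divide by $y-r^*$, let $y\downarrow r^*$ and use $g(r^*)=0$. This gives $W(x,r^*)\ge1/r^*$. For $x<r<r^*$, Lemma 6.4 yields
$$\int(h-C)\,dm_{\sigma_r}=\frac{\beta W(x,r)G(r)}{g(r)}\big(H(r)-C\big)-\beta\int_x^r\big(h(y)-C\big)W(x,y)\,dy .$$
This tends to $+\infty$ as $r\uparrow r^*$. ∎

*Proof of Corollary 4.3.* For $X=|B|$ we have $\alpha=2$ and $Z(\lambda)=\cosh\sqrt{2\lambda}$. Thus (H1)–(H3) hold and $T$ has all moments. The substitution $\lambda=w^2/2$ in (6) gives $h=h_p$.

Put $E_\gamma(z):=e^{-z^2/4}D_\gamma(z)$. We use the standard relations
$$E_\gamma'=-E_{\gamma+1},\qquad E_{\gamma+1}(z)=zE_\gamma(z)-\gamma E_{\gamma-1}(z), \tag{15}$$
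and, for $a>0$, the transform [6, Section 5.6]
$$\int_0^\infty e^{-\lambda y}\,y^{-\beta}E_{p-1}(a/\sqrt y)\,dy=2^{\beta-1/2}\sqrt\pi\,\lambda^{\beta-1}e^{-a\sqrt{2\lambda}}. \tag{16}$$
The integrand in (16) is positive, being a multiple of the convolution of $y^{-\beta}$ with a passage time density. We may therefore insert
$$\frac1{Z(\lambda)}=2\sum_{n\ge0}(-1)^ne^{-(2n+1)\sqrt{2\lambda}}$$
in (5) and invert term by term. By (15),
$$\frac d{dy}\Big[2y^{-\beta}E_{p-1}(a/\sqrt y)\Big]=y^{-\beta-1}E_{p+1}(a/\sqrt y). \tag{17}$$
The differentiated series converges locally uniformly, so $g$ is a positive multiple of $\Theta_p$. The formula for $C_p$ now follows from Theorem 4.2 and Section 2. The asymptotic statement is proved in the Appendix. ∎

## 7. Examples

A second form of $C^*$ is useful for computations. Insert the first expression in (6) into $\int_0^{r^*}hg$ and change the order of integration. By (7), $y^{\beta-1}\,k*g(y)=(y^\beta G(y))'$, and so
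$$C^*=(r^*)^\beta+\int_0^\infty\beta(r^*+y)^{\beta-1}P(y)\,dy,$$
where
$$P(y):=\frac1{\beta G(r^*)}\int_0^{r^*}k(r^*+y-z)g(z)\,dz .$$
The function $P$ decreases to $0$. Moreover $P(0)=1$, by (7) and $g(r^*)=0$. Thus
$$C^*=\mathbb E(r^*+O)^\beta,\qquad\text{where }\ \mathbb P(O>y)=P(y). \tag{18}$$

### 7.1. The modulus of Brownian motion

The product formula for $\cosh$ gives $k(y)=\sum_{n\ge0}e^{-\lambda_ny}$, where $\lambda_n=(2n+1)^2\pi^2/8$. So $O$ is a mixture of exponential laws with rates $\lambda_n$ and weights
$$w_n=\frac1{\beta G(r_p)}\int_0^{r_p}e^{-\lambda_n(r_p-z)}g(z)\,dz .$$
In terms of the upper incomplete gamma function, (18) becomes
$$C_p=\sum_{n\ge0}w_n\lambda_n^{-p/2}e^{\lambda_nr_p}\,\Gamma(1+p/2,\lambda_nr_p).$$

For $p=1$, $G$ is a multiple of $y^{-1/2}\sum_n(-1)^ne^{-(2n+1)^2/(2y)}$, and $r_1$ is the smallest positive root of
$$\sum_{n\ge0}(-1)^n\big((2n+1)^2-y\big)e^{-(2n+1)^2/(2y)}=0 .$$
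Numerically, $r_1\approx0.9034$, $w_0\approx0.9750$, $w_1\approx0.0219$ and $w_2\approx0.0022$. This gives $C_1\approx1.2727$, in agreement with the value found in [19].

### 7.2. The one-sided maximum

For $X=B$ we have $Z(\lambda)=e^{\sqrt{2\lambda}}$, and the moment condition is $p<1$. Here the constant is even more explicit.

**Corollary 7.1.** *Let $0<p<1$, and let $z_p$ be the largest zero of $D_{p+1}$. Every continuous local martingale $M$ with $M_0=0$ satisfies*
$$\mathbb E\langle M\rangle_\infty^{p/2}\le\frac{p\,\Gamma\big(\frac{1-p}2\big)}{\sqrt2\,\Gamma\big(1-\frac p2\big)\,z_p^{\,p+1}}\;\mathbb E\Big(\sup_{t\ge0}M_t\Big)^p,$$
*and the constant is best possible.*

*Proof.* We have $k(y)=(2\pi y)^{-1/2}$, and hence
$$h(y)=c\,y^{\beta-1/2},\qquad c=\frac{\Gamma(1/2-\beta)}{\sqrt2\,\Gamma(1-\beta)}.$$
By (16) and (17), up to a common positive factor,
$$G(y)=2y^{-\beta}E_{p-1}(y^{-1/2}),\qquad g(y)=y^{-\beta-1}E_{p+1}(y^{-1/2}).$$
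Thus $r^*=z_p^{-2}$. By the first relation in (15), $\int_0^{r^*}hg=2cE_p(z_p)$, whereas $G(r^*)=2z_p^{\,p}E_{p-1}(z_p)$. The second relation gives $E_p(z_p)/E_{p-1}(z_p)=p/z_p$. Now apply Theorem 4.2 and Section 2. ∎

### 7.3. Bessel processes and the range

For the Bessel process of dimension $\delta>0$ started at $0$, we have $\alpha=2$ and [9]
$$Z(\lambda)=\sum_{n\ge0}\frac{\Gamma(\delta/2)\,(\lambda/2)^n}{n!\,\Gamma(n+\delta/2)}.$$
This covers the modulus of Brownian motion in every dimension.

Next, let $X_t=\sup_{u\le t}B_u-\inf_{u\le t}B_u$. At time $T_s$ the Brownian motion is at an end point of its range, so (H1) holds by symmetry. Here $Z(\lambda)=\cosh^2\sqrt{\lambda/2}$ [7].

In both examples, Theorems 4.2 and 4.4 apply for all $0<p<2$.

### 7.4. Stable jumps

Let $L$ be a spectrally negative stable process with Laplace exponent $\theta^\alpha$, where $1<\alpha\le2$. For the reflected process $X_t=L_t-\inf_{u\le t}L_u$, Pistorius [15] showed that $\mathbb Ee^{-qT_s}=1/Z^{(q)}(s)$. Here $Z^{(q)}$ is the scale function in terms of which [13] solves the capped Shepp–Shiryaev problem. Hence
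$$Z(\lambda)=Z^{(\lambda)}(1)=\sum_{n\ge0}\frac{\lambda^n}{\Gamma(\alpha n+1)}.$$
This is an entire function of order $1/\alpha<1$ with positive coefficients, so (H3) holds. Theorem 4.2 gives the best constant for every $0<p<\alpha$.

For $X=L$ itself we have $Z(\lambda)=\exp(\lambda^{1/\alpha})$. The constant is finite exactly when $p<1$, and then
$$h(y)=\frac{\Gamma(1/\alpha-\beta)}{\alpha\,\Gamma(1-\beta)}\,y^{\beta-1/\alpha}.$$

## Appendix. The constant for small $p$

We complete the proof of Corollary 4.3, using the notation of Section 7.1. Since $\mathbb EO\le1/\lambda_0$, formula (18) and Jensen's inequality give
$$r_p\le C_p^{2/p}\le r_p+8/\pi^2 .$$
It therefore suffices to prove that $r_p\sim\lambda_0^{-1}\log(1/\beta)$ as $\beta\downarrow0$.

Integrating by parts in $g(y)=\int_0^\infty z^{-\beta}f'(y-z)\,dz$ gives
$$g(y)=f(y)+\beta\int_0^1\frac{f(y)-f(y-z)}{z^{1+\beta}}\,dz-\beta\int_1^\infty\frac{f(y-z)}{z^{1+\beta}}\,dz .$$
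The expansion $f(y)=\frac\pi2\sum_n(-1)^n(2n+1)e^{-\lambda_ny}$ shows that $f(y)\sim\frac\pi2e^{-\lambda_0y}$ and $f'(y)=O(e^{-\lambda_0y})$ as $y\to\infty$. Uniformly in $\beta\le1/2$ and $y\ge2$, the first integral is therefore $O(e^{-\lambda_0y})$. The second integral lies between $y^{-3/2}\,\mathbb P(T\le1)$ and $1$.

Take $y=c\log(1/\beta)$, so that $f(y)$ is of order $\beta^{c\lambda_0}$. For small $\beta$ we obtain $g(y)>0$ if $c\lambda_0<1$, and $g(y)<0$ if $c\lambda_0>1$. By Lemma 4.1(a), $r_p\sim\lambda_0^{-1}\log(1/\beta)$. ∎

## References

[1] Bertoin, J. (1996). *Lévy Processes*. Cambridge Univ. Press.

[2] Burkholder, D. L. (2002). The best constant in the Davis inequality for the expectation of the martingale square function. *Trans. Amer. Math. Soc.* **354** 91–105.

[3] Cho, M. J. and Stockbridge, R. H. (2002). Linear programming formulation for optimal stopping problems. *SIAM J. Control Optim.* **40** 1965–1982.

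[4] Davis, B. (1976). On the $L^p$ norms of stochastic integrals and other martingales. *Duke Math. J.* **43** 697–704.

[5] Dubins, L. E., Shepp, L. A. and Shiryaev, A. N. (1993). Optimal stopping rules and maximal inequalities for Bessel processes. *Theory Probab. Appl.* **38** 226–261.

[6] Erdélyi, A., Magnus, W., Oberhettinger, F. and Tricomi, F. G. (1954). *Tables of Integral Transforms, Vol. I*. McGraw-Hill.

[7] Imhof, J.-P. (1985). On the range of Brownian motion and its inverse process. *Ann. Probab.* **13** 1011–1017.

[8] Jeanblanc, M., Pitman, J. and Yor, M. (2002). Self-similar processes with independent increments associated with Lévy and Bessel processes. *Stochastic Process. Appl.* **100** 223–231.

[9] Kent, J. (1978). Some probabilistic properties of Bessel functions. *Ann. Probab.* **6** 760–770.

[10] Kyprianou, A. E. and Ott, C. (2014). A capped optimal stopping problem for the maximum process. *Acta Appl. Math.* **129** 147–174.

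[11] Loeffen, R. L. and Patie, P. (2010). Absolute ruin in the Ornstein–Uhlenbeck type risk model. Preprint.

[12] Obłój, J. (2007). The maximality principle revisited: on certain optimal stopping problems. In *Séminaire de Probabilités XL* 309–328. Springer.

[13] Ott, C. (2013). Optimal stopping problems for the maximum process with upper and lower caps. *Ann. Appl. Probab.* **23** 2327–2356.

[14] Peskir, G. (1998). Optimal stopping of the maximum process: the maximality principle. *Ann. Probab.* **26** 1614–1640.

[15] Pistorius, M. R. (2004). On exit and ergodicity of the spectrally one-sided Lévy process reflected at its infimum. *J. Theoret. Probab.* **17** 183–220.

[16] Revuz, D. and Yor, M. (1999). *Continuous Martingales and Brownian Motion*, 3rd ed. Springer.

[17] Sato, K. (1999). *Lévy Processes and Infinitely Divisible Distributions*. Cambridge Univ. Press.

[18] Sato, K. and Yamazato, M. (1978). On distribution functions of class $L$. *Z. Wahrsch. Verw. Gebiete* **43** 273–308.

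[19] Schachermayer, W. and Stebegg, F. (2018). The sharp constant for the Burkholder–Davis–Gundy inequality and non-smooth pasting. *Bernoulli* **24** 2499–2530.

[20] Shepp, L. and Shiryaev, A. N. (1993). The Russian option: reduced regret. *Ann. Appl. Probab.* **3** 631–640.
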